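\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bF}{\mathbb F}
\newcommand{\bT}{\mathbb T}
\newcommand{\bI}{\mathbb I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\sL}{\mathscr L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\bp}{{\bar{\mathfrak p}}}
\newcommand{\bG}{\mathbf G}
\newcommand{\llb}{\llbracket}
\newcommand{\rrb}{\rrbracket}
\newcommand{\Fr}{\mathrm{Fr}}
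\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\str}{\mathrm{str}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\coker}{coker}

\title[Iwasawa--Greenberg main conjecture for universal families]{Iwasawa--Greenberg main conjecture for universal families of modular forms and auxiliary tame characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Iwasawa--Greenberg main conjecture for the product of a CM Hida family with the universal family over the $p$-adic Hecke algebra of $\GL_2$, on which no condition at $p$ is imposed. For $p\geq5$ we prove the upper bound for the Selmer group integrally, assuming only that the residual representation is absolutely irreducible over the imaginary quadratic field. Using the lower bound of Castella--Liu--Wan at a single point, we then prove the equality over the whole Hecke algebra, for suitable residually self-dual twists, when the residual representation comes from a weight two newform of square-free level satisfying a Heegner type condition. In particular, the two-variable conjecture holds for every form congruent to such a newform, whatever its weight, character and level.
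\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p\geq 5$ be a prime number and $K$ an imaginary quadratic field in which $p=\fp\bp$ splits. Castella, Liu and Wan \cite{CLW} obtained one divisibility in the two-variable Greenberg type main conjecture over $K$ for a weight $2$ newform of square-free level prime to $p$, after inverting $p$ or all nonzero functions of the cyclotomic variable. In this paper we replace the newform by the whole $p$-adic Hecke algebra to which it belongs. Over this algebra we prove the opposite divisibility and, under assumptions on the residual data, the integral equality.

Let $\bar\rho$ be a two-dimensional modular residual representation of $G_\bQ$. We assume throughout that
\begin{equation}\tag{irr}\label{eq:irr}
\text{$\bar\rho|_{G_K}$ is absolutely irreducible.}
\end{equation}
Let $\bT$ be the component attached to $\bar\rho$ of the $p$-adic Hecke algebra of a tame level $N$, with coefficients in a $p$-adic ring of integers $\cO$. Its points include all newforms of level dividing $Np^\infty$ and weight at least $1$ which lift $\bar\rho$, as well as non-classical eigenforms. Let $\Gamma_K$ be the Galois group of the $\bZ_p^2$-extension of $K$. Put $\Lambda=\cO\llb\Gamma_K\rrb$ and write $\Psi_K:G_K\to\Lambda^\times$ for the tautological character. Fix an algebraic Hecke character $\xi$ of $K$.

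To an $\cO$-valued point of $\bT$ with Galois representation $\rho$ we attach
\[
V_\rho=\rho|_{G_K}\otimes\xi\Psi_K,\qquad M_\rho=\Hom_\Lambda(V_\rho,\Lambda)(1),\qquad A_\rho=M_\rho\otimes_\Lambda\Lambda^\vee,
\]
and the dual Selmer group
\[
X_{\rho,K,\xi}=\ker\Big\{H^1(K,A_\rho)\longrightarrow\prod_{w\neq\fp}H^1(I_w,A_\rho)\Big\}^\vee .
\]
For a weight $2$ newform with trivial character, this is the module studied in \cite{CLW}. Its characteristic ideal is understood to be $0$ if it is not torsion.

Put $B=\bT\llb\Gamma_K\rrb$, and let $S$ be a finite set containing all the bad primes. In \S\ref{sec:objects} we define an $S$-imprimitive dual Selmer group $\mathbf X^S$ over $B$ and recall the $S$-imprimitive $p$-adic $L$-function $\sL^S\in B$. The latter is Hida's Rankin--Selberg function, multiplied by the congruence power series of the CM family. Specializing it at $\rho$ and restoring the Euler factors gives a function $\sL_{\rho,K,\xi}$. The conjecture we are interested in is the following instance of \cite{Gr}; see \cite{Lo} for the role of universal families.

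\begin{conj}\label{conj}
$\Fitt_B(\mathbf X^S)=(\sL^S)$.
\end{conj}

By Lemma~\ref{lem:prim}, it implies the two-variable main conjecture
\begin{equation}\label{eq:pointwise}
\ch_\Lambda(X_{\rho,K,\xi})=(\sL_{\rho,K,\xi})
\end{equation}
at every point $\rho$ of $\bT$. Our main result, Theorem~\ref{thm:main}, has three parts.
\begin{enumerate}
\item The inclusion $\sL^S\in\Fitt_B(\mathbf X^S)$ holds for all $\bar\rho$, $\xi$ and $N$.
\item The equality for one nonzero specialization implies Conjecture~\ref{conj} for all $N$.
\item Conjecture~\ref{conj} holds for all $N$ if $\bar\rho$ comes from a weight $2$ newform of square-free level, $\xi$ is residually self-dual, and some local conditions are satisfied.
\end{enumerate}
For example, let $\mathcal E/\bQ$ be a semistable elliptic curve with good reduction at $p\geq 11$. Suppose that $2$, $p$ and the bad primes split in $K$, and take $\xi$ to be the Teichm\"uller character, which gives the central twist. Then \eqref{eq:pointwise} holds for every $p$-adic eigenform congruent to $\mathcal E$. Such a form may have any weight and any tame conductor, may be supercuspidal at $p$, and need not be classical. We do not prove the lower bound for general $\bar\rho$ and $\xi$; part (2) reduces it to a single point.

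The lower bounds in this subject come from Eisenstein congruences on $\mathrm{GU}(3,1)$ \cite{Wan,CLW,FW}. Upper bounds have been obtained from the Euler system of Beilinson--Flach classes under large image hypotheses \cite{KLZ,BL}. These classes also relate the two-variable conjecture to other main conjectures. This is used in \cite{BSTW,CGS,BCS} for elliptic curves, in \cite{Xu1} for ordinary forms, and in \cite{CLW2} for non-ordinary forms of weight less than $p$. All these results on the Greenberg type conjecture impose a condition on $\rho$ at $p$. Over universal families, the $p$-adic $L$-function is constructed in \cite{Lo,HL}, and Kato's cyclotomic conjecture is studied in \cite{FW}, where an equality is also propagated along the family. To our knowledge, neither (1) nor (3) has appeared before.

The key idea is to twist by Dirichlet characters of large $p$-power order until the divisor of the Selmer complex becomes reduced. The upper bound then only requires the $L$-function to vanish at enough points of this divisor. In \S\ref{sec:BF} we deduce such a vanishing from the reciprocity law of Loeffler--Zerbes. No norm relations are used, which is why \eqref{eq:irr} suffices. In \S\ref{sec:aux} we construct the twists. We use the ultraproduct formalism of Sweeting \cite{Sw}, and the formula for the derivative in a tame direction is that of the height pairing of a mixed extension \cite{Ne1}. Making this derivative generic by commutators and the Chebotarev theorem is the method of \cite[\S4]{Xu2}, where it is attributed to a 2026 manuscript of OpenAI and to work of Fan and Wan. What we add is the Bertini type statements of \S\ref{sec:choice} and their use in \S\ref{sec:upper} to prove the upper bound. In \S\ref{sec:mc} we combine the upper bound with \cite{CLW}. As in \cite{SU,Wan}, the remaining ambiguity is removed by an anticyclotomic $\mu$-invariant.

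\medskip
\noindent\textbf{Notation.}
We fix an isomorphism $\overline\bQ_p\cong\mathbb C$ and an embedding of $K$ inducing $\fp$. The ring $\cO$ has uniformizer $\varpi$ and residue field $\bF$, and is enlarged when necessary. We write $\cO^\ur$ for its completed maximal unramified extension. We denote by $\Fr$ a geometric Frobenius, by $\epsilon$ the cyclotomic character and by $\omega$ the Teichm\"uller character. For a newform $f$, the trace of $\rho_f(\Fr_\ell)$ is $a_\ell(f)$. Hecke characters are viewed as Galois characters as in \cite{CLW}: one of $\infty$-type $(k_1,k_2)$ agrees with $\epsilon^{k_1}$ and $\epsilon^{k_2}$ on open subgroups of $I_\fp$ and $I_\bp$ respectively. The superscript $\vee$ denotes the Pontryagin dual, $*$ the linear dual, and $\doteq$ means equality up to a unit.

\section{Selmer complexes and $p$-adic $L$-functions over the Hecke algebra}\label{sec:objects}

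\subsection{Our setup}
Let $N$ be prime to $p$, and let $S$ be a finite set of primes containing the divisors of $pND_K$ and the primes above which $\xi$ ramifies. Consider the $\cO$-algebra generated by the Hecke operators $T_n$, with $n$ prime to $S$, acting on $\bigoplus_{j=2}^kS_j(\Gamma_1(N))$. Let $\bT$ be the inverse limit over $k$ of its localizations at $\bar\rho$, which we assume to be nonzero. This is a complete Noetherian local ring carrying a deformation $\rho_\bT$ of $\bar\rho$. We put
\[
\mathbf V=\rho_\bT|_{G_K}\otimes\xi\Psi_K,\qquad \mathbf M=\Hom_B(\mathbf V,B)(1),
\]
and write $\bar M$ for the residual representation of $\mathbf M$.

Let $\Gamma_\fp$ be the Galois group of the $\bZ_p$-extension of $K$ unramified outside $\fp$, and $\Gamma_\cyc$ that of the cyclotomic $\bZ_p$-extension. The latter is totally ramified at $\bp$, so $\Gamma_K=\Gamma_\fp\times\Gamma_\cyc$. We write
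\[
\bI=\cO\llb\Gamma_\fp\rrb,\qquad \cO\llb\Gamma_\cyc\rrb=\cO\llb T\rrb,\qquad B_0=\bT\hat\otimes\bI,\qquad B=B_0\llb T\rrb .
\]
Choose an algebraic character $\psi$ of $G_\bQ$, ramified only at split primes in $S$, such that $\xi\psi^{-1}$ is unramified at $\bp$ and at one prime above each other split prime. The twists of $\xi\psi^{-1}$ by characters of $\Gamma_\fp$ define a primitive CM Hida family $\mathbf g$ over $\bI$, of some tame level $N_{\mathbf g}$. Infinitely many of its members are ordinary stabilizations of newforms $g$ of level $N_{\mathbf g}$. We call these members \emph{crystalline}.

\begin{defn}
A point $b=(f,g)$ of $B_0$ is \emph{good} if $f$ is a newform of level prime to $p$ and weight $k\geq2$ whose Hecke roots at $p$ satisfy $0<v_p(\alpha)<v_p(\beta)$, and $g$ is a crystalline member of $\mathbf g$ of weight $l>k$.
\end{defn}

For such an $f$, the representation $\rho_f|_{G_{\bQ_p}}$ is absolutely irreducible, as it is crystalline and not ordinary.

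\begin{lemma}\label{lem:dense}
An element of $B_0$ which vanishes at all good points is zero.
\end{lemma}
\begin{proof}
A newform of level prime to $p$ and weight at least $2$ has a $p$-stabilization of positive slope. On the eigencurve \cite{Bu}, this is a limit of classical points of the same slope and arbitrarily large weight. These come from newforms $f$ as in the definition. Hence such $f$ are Zariski dense in $\bT$. For each of them there are infinitely many choices of $g$.
\end{proof}

\subsection{The Selmer complex}
Let $M$ be a deformation of $\bar M$, unramified outside $S$, over a complete Noetherian local ring $R$ with finite residue field. Define
\[
C(M)=\mathrm{Cone}\big(C^\bullet(G_{K,S},M)\longrightarrow C^\bullet(K_\bp,M)\big)[-1],
\]
and define $C^\dagger(M)$ in the same way with $\fp$ in place of $\bp$.

\begin{lemma}\label{lem:square}
The complex $C(M)$ is represented, compatibly with base change, by a map $\Theta:R^d\to R^d$ in degrees $1$ and $2$, where $d=\dim H^1(C(\bar M))$. Likewise $C^\dagger(M)$ is represented by a square matrix $\Theta^\dagger$.
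\end{lemma}
\begin{proof}
The complex is perfect and commutes with base change \cite{Ne2}. Clearly $H^0(C(\bar M))=0$. The group $H^3(C(\bar M))$ is dual to a subgroup of $H^0(K,\bar M^*(1))$, which vanishes by \eqref{eq:irr}. The global and local Euler characteristics are both $-2$. Take a minimal free resolution.
\end{proof}

For $M=\mathbf M$ we put $F^S=\det\Theta$ and $F^{S\dagger}=\det\Theta^\dagger$. These elements of $B$ are well defined up to units. We define
\[
\mathbf X^S=H^1\big(C(\mathbf M\otimes_BB^\vee)\big)^\vee .
\]
This is the cokernel of the transpose of $\Theta$, so $\Fitt_B(\mathbf X^S)=(F^S)$. For a point $\rho$ of $\bT$, let
\[
P(\rho)=\prod_{w\mid v,\ v\in S\setminus\{p\}}\det\big(1-\Fr_w\mid V_\rho^{I_w}\big)\in\Lambda .
\]
We write $P(b)\in\cO\llb T\rrb$ for its specialization at a point $b$ of $B_0$. Since $\Fr_w$ is nontrivial in $\Gamma_\cyc$, we have $P(b)\not\equiv0\bmod\varpi$.

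\begin{lemma}\label{lem:prim}
$(F^S(\rho))=P(\rho)\ch_\Lambda(X_{\rho,K,\xi})$.
\end{lemma}
\begin{proof}
Every finite place $w\neq\fp$ is unramified in $\Gamma_\fp$ and has nontrivial Frobenius there. So $\Fr_w-1$ is injective on the dual of $A_\rho^{I_w}$, and unramified classes in $H^1(K_w,A_\rho)$ are trivial. For $w\nmid p$, local duality now gives $H^1(K_w,A_\rho)^\vee=V_\rho^{I_w}/(\Fr_w-1)$.

Let $\Sel^S$ be the kernel of $H^1(G_{K,S},A_\rho)\to H^1(K_\bp,A_\rho)$. It is the quotient of $H^1(C(A_\rho))$ by $H^0(K_\bp,A_\rho)$, whose dual is finitely generated over $\cO$ and hence pseudo-null. Thus the dual of $\Sel^S$ has characteristic ideal $(F^S(\rho))$. If $F^S(\rho)=0$, both sides in the lemma vanish. Otherwise, by global duality, the kernel of $H^1(G_{K,S},V_\rho)\to H^1(K_\fp,V_\rho)$ has rank $0$. It is torsion free by \eqref{eq:irr}, so it is zero. By the Poitou--Tate sequence, $\Sel^S$ then surjects onto the sum of the $H^1(K_w,A_\rho)$ for $w$ above $S\setminus\{p\}$. The kernel of this map is dual to $X_{\rho,K,\xi}$.
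\end{proof}

\subsection{The $p$-adic $L$-function}
Consider the $\bI$-adic ordinary cusp forms on $\Gamma_0(N_{\mathbf g})$ with the character of $\mathbf g$. They carry a Hecke equivariant functional $\ell_{\mathbf g}$, with values in $\mathrm{Frac}(\bI)$, such that $\ell_{\mathbf g}(\mathbf g)=1$. Its denominator $H_\xi\in\bI$ is the congruence power series of $\mathbf g$. For a crystalline member $g$ with unit root $\alpha_g$ and other root $\beta_g$, put
\[
\Omega(g)=\Big(1-\frac{\beta_g}{\alpha_g}\Big)\Big(1-\frac{\beta_g}{p\alpha_g}\Big)\langle g,g\rangle_{\Gamma_0(N_{\mathbf g})}.
\]

\begin{prop}\label{prop:L}
There is a unique $\sL^S\in B$ with the following property. Let $f$ be a point of $\bT$ given by a newform of level prime to $p$ and weight $k\geq2$. Let $\tau$ be a character of $\Gamma_K$ such that $\xi\tau$ is crystalline at $\fp$ and $\bp$, of $\infty$-type $(k_1,k_2)$ with $k_1\leq0$ and $k_2\geq k$. Let $g$ be the corresponding member of $\mathbf g$, of weight $l=k_2-k_1+1$, and let $V,M$ be the specializations of $\mathbf V,\mathbf M$. Then
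\begin{equation}\label{eq:interp}
\sL^S(f,\tau)=\frac{H_\xi(g)}{\Omega(g)}\cdot\frac{i^{l-k}\,\Gamma(k_2)\Gamma(k_2-k+1)}{2^{2k_2+l-k}\,\pi^{2k_2-k+1}}\cdot\frac{L_\bp(0,V)}{L_\bp(0,M)}\cdot L^S(0,V).
\end{equation}
\end{prop}
\begin{proof}
This is Hida's construction \cite{Hi88}, applied to the universal family as in \cite{Lo,HL}. We recall it to keep track of the denominator. The series $\sum_{(n,S)=1}T_nq^n$ is a $p$-adic cusp form with coefficients in $\bT$. Twist it by the prime-to-$p$ part of $\psi$, and multiply it by Katz's $p$-depleted Eisenstein family, with parameters chosen so that the product has the weight of $\mathbf g$. Take the ordinary projection and the trace to level $\Gamma_0(N_{\mathbf g})$ with the character of the conjugate family of $\mathbf g$. All these operations preserve integrality. Finally apply $H_\xi$ times the functional attached to the conjugate family. This is integral because the Atkin--Lehner operator at $N_{\mathbf g}$ exchanges the two families.

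The Rankin--Selberg integral gives \eqref{eq:interp}; see \cite[Theorem 2.7.4]{KLZ} for this form of the formula. The points $(f,\tau)$ are Zariski dense, which gives uniqueness.
\end{proof}

We set $\sL_{\rho,K,\xi}=\sL^S(\rho)/P(\rho)$. Suppose that $(N,S)$ is enlarged to $(N',S')$. Under the natural map to $B$ we then have
\begin{equation}\label{eq:enlarge}
\sL^{S'}\longmapsto e\,\sL^S,\qquad (F^{S'})\longmapsto(e\,F^S),\qquad e=\prod_{w\mid v,\ v\in S'\setminus S}\det(1-\Fr_w\mid\mathbf V).
\end{equation}
The first formula follows from \eqref{eq:interp}, and the second from the localization triangle. The element $e$ is nonzero modulo the maximal ideal of $B_0$, so it is not a zero divisor.

\subsection{Statement of the upper bound}

\begin{thm}\label{thm:upper}
$F^S$ divides $\sL^S$ in $B$.
\end{thm}

The proof occupies the next three sections.

\section{The $p$-adic $L$-function at good points}\label{sec:BF}

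In this section $b=(f,g)$ is a good point.

\subsection{The Beilinson--Flach classes}
The \emph{weight} of a character $\kappa$ of $\Gamma_\cyc$ is $\log\kappa(\gamma)/\log\epsilon(\gamma)$, for any $\gamma\neq1$.

\begin{prop}\label{prop:BF}
There is a finite set of rational numbers, depending only on $\xi$ and on the weights of $f$ and $g$, with the following property. If the weight of $\kappa$ is not in this set, then
\[
F^S(b,\kappa)=0\quad\Longrightarrow\quad\sL^S(b,\kappa)\,F^{S\dagger}(b,\kappa)=0 .
\]
\end{prop}

We call the excluded characters \emph{special}. They form a closed set, which is a finite union of cosets of the group of finite order characters and does not depend on $N$ or $S$.

\begin{proof}
Let $M$ be the specialization of $\mathbf M[1/p]$ at $(b,\kappa)$, and $D$ the $(\varphi,\Gamma)$-module of $M|_{G_{K_\bp}}$ over the Robba ring. The two refinements of $f$ give saturated rank one submodules $D_\alpha,D_\beta\subset D$. The quotient $D/(D_\alpha\oplus D_\beta)$ is the reduction of a rank one module modulo $t^{k-1}$, where $t$ is Fontaine's period. On the reduction modulo $t$ of a rank one module of nonzero weight, $\gamma-1$ is bijective for any $\gamma\in\Gamma$ of infinite order. So, outside finitely many weights of $\kappa$,
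\begin{equation}\label{eq:lines}
H^1(K_\bp,M)=H^1(D)=H^1(D_\alpha)\oplus H^1(D_\beta),
\end{equation}
and both summands are lines.

We apply \cite{LZ} to the ordinary stabilization of $g$ and to the $\alpha$-stabilization of $f$, twisted by the prime-to-$p$ part of $\psi$. Both are noble in the sense of that paper, because the Hecke roots are distinct and the slopes are not critical. Under Shapiro's lemma, the unramified quotient of $\rho_g^*|_{G_{\bQ_p}}$ corresponds to the place $\bp$. By \cite[Theorem A and Theorems 7.1.2, 7.1.4, 7.1.5]{LZ}, there is an analytic family of classes $z_\alpha(\kappa)\in H^1(G_{K,S},M)$ with the following properties.
\begin{itemize}
\item Its localization at $\bp$ comes from a class in the Iwasawa cohomology of $D_\alpha$.
\item The Perrin-Riou logarithm, which is linear over the analytic functions of $\kappa$, sends this class to a unit multiple of $e_cL_p$.
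\end{itemize}
Here $L_p$ is Hida's $p$-adic Rankin--Selberg $L$-function of the pair, with $g$ dominant. The factor $e_c(\kappa)$ has the form $c^2-\zeta c^a\kappa(c)^2$, where $c>1$ is an auxiliary integer prime to $p$, $\zeta$ is a root of unity, and the integer $a$ depends only on $\xi$ and the weights. Taking logarithms, we see that $e_c(\kappa)\neq0$ once one more weight is excluded.

The function $L_p$ interpolates the Rankin Dirichlet series of the two newforms, whose local factors are inverses of polynomials. Comparison with \eqref{eq:interp}, as $g$ varies in a small disc, shows that $\sL^S(b)$ is a multiple of $L_p$.

Now suppose that $\sL^S(b,\kappa)\neq0$. Then the above Iwasawa cohomology class is not divisible by the maximal ideal of $\kappa$, so its specialization in $H^1(D_\alpha)$ is nonzero. The same holds for $\beta$. By \eqref{eq:lines}, the map $H^1(G_{K,S},M)\to H^1(K_\bp,M)$ is surjective. Hence $H^2(C(M))$ injects into $H^2(G_{K,S},M)$. The latter group is a quotient of $H^2(C^\dagger(M))$, because $H^2(K_\fp,M)=0$. So $H^2(C(M))\neq0$ implies $H^2(C^\dagger(M))\neq0$.
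\end{proof}

\subsection{The Euler factors at the bad primes}

\begin{lemma}\label{lem:euler}
$P(b)$ divides $\sL^S(b)$ in $\cO\llb T\rrb$.
\end{lemma}
\begin{proof}
With $f$ and $g$ fixed, the construction in Proposition~\ref{prop:L} can be repeated with arbitrary data at the primes $v\in S\setminus\{p\}$. These data are vectors in the two automorphic representations and a Schwartz function on $\bQ_v^2$. One multiplies the first vector by the Eisenstein measure attached to the Schwartz function (see \cite[\S7]{LPSZ}), projects to the finite-dimensional space of ordinary forms of weight $l$, and pairs with the second vector. The result lies in $\cO\llb T\rrb[1/p]$, after enlarging $\cO$.

Its values at the characters $\kappa$ of a fixed critical weight are Rankin--Selberg integrals. They are products of local zeta integrals, and only those at $S\setminus\{p\}$ depend on the data. By \cite[\S14]{Ja}, the local $L$-factor at $v$ is a finite sum of local zeta integrals, identically in unramified twists. By local-global compatibility, it is the inverse of the factor of $P(b)$ at $v$. Hence a finite sum of these measures equals $\sL^S(b)/P(b)$ up to a unit of $\cO\llb T\rrb[1/p]$. As $\varpi\nmid P(b)$, the lemma follows.
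\end{proof}

\section{The auxiliary tame characters}\label{sec:aux}

\subsection{The auxiliary data}
Put $\bar W=\Ind_K^\bQ\bar M$. By \eqref{eq:irr}, the commutator subgroup of $\bar\rho(G_K)$ is nontrivial, and it is not a $p$-group. So the closed commutator subgroup of $G_K$ contains an element $\sigma_0$, of profinite order prime to $p$, with $\bar\rho(\sigma_0)\neq1$. Since $\bar\rho(\sigma_0)$ is semisimple of determinant $1$, the element $\sigma_0$ has no eigenvalue $1$ on $\bar W$. It acts trivially on $\mu_{p^\infty}$ and on every pro-$p$ Galois extension of $\bQ(\mu_p)$.

Fix a non-principal ultrafilter on the positive integers. Limits in $n$, and the words ``almost all $n$'', refer to it.

\begin{defn}
An \emph{auxiliary character} is a sequence of characters $\chi_n:G_\bQ\to\bZ/p^{m_n}\bZ$, with $m_n\to\infty$, such that for almost all $n$:
\begin{itemize}
\item $\chi_n$ is totally ramified at two primes outside $S$ and unramified elsewhere;
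\item Frobenius elements at these two primes have no eigenvalue $1$ on $\bar W$;
\item $\chi_n$ vanishes on the decomposition groups of the primes in $S$.
\end{itemize}
An \emph{auxiliary datum} is a tuple $Q=(\chi_1,\dots,\chi_r)$ of auxiliary characters with disjoint ramification. We write $Q_n$ for the set of its $2r$ primes at stage $n$.
\end{defn}

The primes $q\in Q_n$ are $1$ modulo $p$. So $H^*(\bQ_q,\bar W)=0$, and their Euler factors in \eqref{eq:enlarge} are units.

Let $x=(x_1,\dots,x_r)$, and let $\Delta_n$ be the product of the targets of the $\chi_{i,n}$. We view $B[\Delta_n]$ as a quotient of $B\llb x\rrb$, and consider over it the twist of $\mathbf M$ by $\prod_i(1+x_i)^{\chi_{i,n}}$. Lemma~\ref{lem:square}, applied with the set $S\cup Q_n$, gives matrices $\Theta_n,\Theta_n^\dagger$ whose sizes do not depend on $n$. Denote their determinants by $F_n,F_n^\dagger$.

The twist of $\rho_\bT$ by the inverse character defines a homomorphism to $\bT[\Delta_n]$ from the Hecke algebra of tame level $N\prod_{q\in Q_n}q^2$. Let $\sL_n\in B[\Delta_n]$ be the image of $\sL^{S\cup Q_n}$. By compactness we can pass to the limit, and we obtain
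\[
F_Q,\ F_Q^\dagger,\ \sL_Q\in B\llb x\rrb .
\]
By \eqref{eq:enlarge}, setting some of the variables equal to $0$ gives, up to units, the elements attached to the remaining characters. In particular
\begin{equation}\label{eq:origin}
F_Q(0)\doteq F^S,\qquad\sL_Q(0)\doteq\sL^S .
\end{equation}

These limits have the following cohomological meaning (cf.\ \cite{Sw}). Let $\bG$ be the ultraproduct of the groups $G_{\bQ,S\cup Q_n}$. Each $\chi_i$ defines a homomorphism $\bG\to\bZ_p$, so $\bG$ acts on the $B\llb x\rrb$-module
\[
W_Q=\Ind_K^\bQ\mathbf M\otimes\prod_i(1+x_i)^{\chi_i}.
\]
For $\bG$ and its decomposition groups, we use only those cochains whose reduction to each finite quotient of the coefficients is an ultraproduct of continuous cochains. A cochain with values in a vector space is required to lie in a lattice. Modulo any open ideal, $W_Q$ agrees with its stage $n$ version for almost all $n$. Therefore $\lim\Theta_n$ and $\lim\Theta_n^\dagger$ represent the two Selmer complexes formed with these cochains, compatibly with continuous base change. For fixed finite coefficients, the cohomology groups at stage $n$ have bounded order. So the Euler characteristic formula and Poitou--Tate duality pass to the limit.

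\subsection{The Bockstein pairings}
Let $E$ be a local field and $y:B\llb x\rrb\to\cO_E$ a local homomorphism. Write $W_y=\Ind M_y$ for the resulting $E$-representation of $\bG$. We use two types of $y$.
\begin{itemize}
\item[(R)] The datum $Q$ is empty, $E=\bF(\!(T)\!)$, and $y$ is reduction modulo the maximal ideal of $B_0$. After enlarging $\bF$, either $W_y$ is absolutely irreducible, or it is the sum of two non-isomorphic extensions of $M_y$ to $G_\bQ$.
\item[(G)] The field $E$ has characteristic $0$ and $y$ lies over a good point. Then $W_y$ is absolutely irreducible, because $M_y$ and its conjugate have different determinants.
\end{itemize}
Let $U$ be an irreducible summand of $W_y$, and put $U'=U^*(1)$. We have $H^0(\bQ_p,U)=H^2(\bQ_p,U)=0$. In case (R) this is due to the cyclotomic twist, and in case (G) to the irreducibility of $\rho_f|_{G_{\bQ_p}}$. Moreover $H^1(\bQ_p,U)$ surjects onto the two-dimensional space $H^1(K_\bp,M_y)$. In case (R), all local cohomology at $S\setminus\{p\}$ vanishes.

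Let $C^\rel(U)$ be the Selmer complex with the unramified condition at $S\setminus\{p\}$ and no condition at $p$. Let $C^\str(U)$ be the one with the zero condition at $p$ instead. Both have cohomology only in degrees $1$ and $2$. The group $\Sel(U)=H^1(C^\rel(U))$ consists of the classes in $H^1(\bG,U)$ which are unramified at $S\setminus\{p\}$. Global duality gives
\[
H^2(C^\str(U))=\Sel(U')^* .
\]

Call an auxiliary character $\chi$ \emph{new} if it vanishes on the decomposition groups of the primes of $Q$. Allowing ramification at its two primes does not change the above complexes, because the local cohomology there is zero. For $c\in\Sel(U)$, the cocycle $\chi\cup c$ vanishes identically on the decomposition groups at $S$. It therefore defines a class in $H^2(C^\str(U))$. This gives a bilinear form $\delta_\chi$ on $\Sel(U)\times\Sel(U')$. We write $\cV(U)$ for the space of all such bilinear forms, and $\cV_y$ for the sum of the $\cV(U)$ over the irreducible summands of $W_y$.

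\begin{prop}\label{prop:bock}
Let $U_1,\dots,U_m$ be the irreducible summands of one or several $W_y$ over the same field $E$, and suppose that they are pairwise non-isomorphic. Suppose that some $z\in\bG$ acts on $U_j$ and $U_j'$ by scalars $\lambda_j$ and $\lambda_j^{-1}$, with $\lambda_i\lambda_j\neq1$ for all $i,j$. Then there is an additive subgroup $\cB\subset\bigoplus_j\cV(U_j)$ with the following properties.
\begin{enumerate}
\item Each element of $\cB$ equals $\delta_\chi$ for a new auxiliary character $\chi$, whose primes can be chosen to avoid any given finite set at each stage.
\item $\cB$ spans $\bigoplus_j\cV(U_j)$ over $E$.
\item If all the $\lambda_j$ equal $\lambda$, then $\cB$ is stable under multiplication by $\lambda+\lambda^{-1}-2$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cN\subset\bG$ be the subgroup which acts trivially on the $U_j$ and on $\mu_{p^\infty}$. Cocycles restrict to equivariant homomorphisms on $\cN$. We define $\cB$ to be the group generated by the forms
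\begin{equation}\label{eq:comm}
(c,c')\longmapsto\langle c(\gamma_2),c'(\gamma_1)\rangle-\langle c(\gamma_1),c'(\gamma_2)\rangle,\qquad\gamma_1,\gamma_2\in\cN .
\end{equation}

(1) Let $c$ and $c'$ run over cocycles representing bases of $\Sel(U_j)$ and $\Sel(U_j')$. The local invariants of $c\cup c'$ vanish away from $p$, and hence at $p$ by reciprocity. As $\bQ$ has class number one, $c\cup c'=d\phi$ for a cochain $\phi:\bG\to E(1)$. When $\sigma-1$ is invertible on $U_j$, put
\[
w_\sigma=(\sigma-1)^{-1}c(\sigma),\qquad t(\sigma)=\phi(\sigma)-\langle w_\sigma,c'(\sigma)\rangle .
\]
On $\cN$ we have $\phi(\gamma_1\gamma_2)=\phi(\gamma_1)+\phi(\gamma_2)-\langle c(\gamma_1),c'(\gamma_2)\rangle$. So the value of $\phi$ on $\gamma_1\gamma_2\gamma_1^{-1}\gamma_2^{-1}$ is \eqref{eq:comm}. On the commutator subgroup $[\cN,\cN]$, the cocycles $c,c'$ vanish and $\phi$ is additive. Thus every element of $\cB$ has the form
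\begin{equation}\label{eq:diff}
(c,c')\longmapsto\phi(\gamma)=t(\gamma\sigma_0)-t(\sigma_0)
\end{equation}
for some $\gamma\in[\cN,\cN]$.

Let $\sigma=(\sigma_n)$ be $\gamma\sigma_0$ or $\sigma_0$. For each fixed $a$ and almost all $n$, the element $\sigma_n$ acts trivially on
\[
\bQ\big(\mu_{p^a},\,v^{1/p^a}:v\in S\cup Q_n\big),
\]
since this is an abelian $p$-extension of $\bQ(\mu_{p^a})$. The same then holds with $a=m_n$, for some sequence $m_n\to\infty$. The representations $U_j$ and the cochains $c,c',\phi$ amount to countably many functions with finitely many values. Apply the Chebotarev theorem at stage $n$ to the above field and to the first $n$ of these functions. We get primes $q=(q_n)$ which split in that field, and whose Frobenius agrees with $\sigma$ on all the functions.

In particular $q_n\equiv1\bmod p^{m_n}$, and every $v\in S\cup Q_n$ is a $p^{m_n}$-th power modulo $q_n$. So a character $\chi_{q,n}$ of conductor $q_n$ and order $p^{m_n}$ vanishes on the decomposition groups at $S\cup Q_n$. We normalize it to take the value $1$ on the generator of tame inertia given by a fixed basis of $\bZ_p(1)$. Let $q$ and $q'$ be obtained in this way from $\gamma\sigma_0$ and $\sigma_0$. Then $\chi=\chi_q-\chi_{q'}$ is a new auxiliary character.

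We compute $\delta_\chi$ by the cochain formula for the Poitou--Tate pairing. Globally, $(\chi\cup c)\cup c'=-d(\chi\cup\phi)$. At the primes of $S$ and $Q$, the local trivialization of $\chi\cup c$ is $0$, and $\chi\cup\phi$ also vanishes there. At $q$ we have $c=dw_\sigma$, so $\chi\cup c=-d(\chi\cup w_\sigma)$. Up to a universal sign, the contribution of $q$ is therefore
\[
\mathrm{inv}_q\big(\chi\cup(\phi-w_\sigma\cup c')\big).
\]
The cocycle $\phi-w_\sigma\cup c'$ is an unramified homomorphism whose value on Frobenius is $t(\sigma)$. By the formula for the tame symbol, the contribution is $\pm t(\gamma\sigma_0)$. That of $q'$ is $\mp t(\sigma_0)$. Hence \eqref{eq:diff} equals $\delta_{\chi}$ or $\delta_{-\chi}$.

(2) The element $z$ is central in $\bG/\cN$. If a cocycle $c$ of $U_j$ vanishes on $\cN$, then $c(zh)=c(hz)$ gives $(\lambda_j-1)c(h)=(h-1)c(z)$ for all $h$, and so $c$ is a coboundary. The same holds for $U'_j$. Consider the evaluation map
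\[
\cN\longrightarrow J\oplus J',\qquad J=\bigoplus_j\Hom(\Sel(U_j),U_j),\quad J'=\bigoplus_j\Hom(\Sel(U'_j),U'_j).
\]
The span of its image is a subrepresentation. The eigenvalues of $z$ on $J$ and on $J'$ are disjoint, so this span is the sum of its two projections. By Schur's lemma, a proper subrepresentation of $J$ is killed by evaluation at a nonzero class in some $\Sel(U_j)$. We have just excluded this, and likewise for $J'$. So the span is $J\oplus J'$. Since \eqref{eq:comm} is bilinear in the images of $\gamma_1$ and $\gamma_2$, statement (2) follows.

(3) Replace $\gamma_1$ by $(z\gamma_1z^{-1})(z^{-1}\gamma_1z)\gamma_1^{-2}$ in \eqref{eq:comm}.
\end{proof}

\subsection{The leading term of the determinant}
Let $b$ be a good point, which we may assume to be $\cO$-valued. Put $R=\cO\llb T,x\rrb$, and let $W_R$ be the specialization of $W_Q$ at $b$. Let $\tilde C$ be obtained from the Selmer complex $C$ over $R$ by imposing the unramified condition at $S\setminus\{p\}$. There is an exact triangle
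\[
\tilde C\longrightarrow C\longrightarrow\bigoplus_{v\in S\setminus\{p\}}\Big[H^1(I_v,W_R)\xrightarrow{\Fr_v-1}H^1(I_v,W_R)\Big],
\]
whose last term lies in degrees $1$ and $2$. After inverting $p$, this term consists of free modules. Its determinant is $P(b)$ up to a unit, because the auxiliary characters are trivial at $S$. The fibers of $\tilde C[1/p]$ have cohomology only in degrees $1$ and $2$. So $\tilde C[1/p]$ is locally represented by a square matrix, with determinant $F_Q(b)/P(b)$ up to a unit. The same applies to $C^\dagger$. As $\varpi\nmid P(b)$, we get
\[
F_Q(b)=P(b)F^\pr_Q,\qquad F_Q^\dagger(b)=P(b)F_Q^{\dagger\pr},\qquad F_Q^\pr,F_Q^{\dagger\pr}\in R .
\]
In case (R) the unramified conditions change nothing, and we write $F^\pr$ for the reduction of $F$.

\begin{prop}\label{prop:lead}
For $y$ of type \textup{(R)} or \textup{(G)}, there is a nonzero homogeneous polynomial $\Phi_y$ on $\cV_y$ with the following property. Let $Q'$ be obtained from $Q$ by adjoining new auxiliary characters $\chi'_i$, with variables $x'=(x'_i)$. Suppose that their Bockstein pairings $\delta_i$ span $\cV_y$. Then:
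\begin{enumerate}
\item the lowest degree part of $F^\pr_{Q'}(y,x')\in E\llb x'\rrb$ is a nonzero constant times $\Phi_y(\sum_ix'_i\delta_i)$;
\item in case \textup{(G)}, the product $F^\pr_{Q'}(y,x')F^{\dagger\pr}_{Q'}(y,x')$ is nonzero and square-free in $E\llb x'\rrb$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $U$ be an irreducible summand of $W_y$, and put $H^i=H^i(C^\rel(U))$. Over $E\llb x'\rrb$, the complex $C^\rel$ of the twist of $U$ is represented by a matrix $\partial(x'):H^1\to H^2$ with $\partial(0)=0$. The characters are trivial at $p$, so localization at $p$ is given by a matrix $\mathrm{loc}(x'):H^1\to H^1(\bQ_p,U)$. The combined matrix
\[
\Xi(x')=(\partial(x'),\mathrm{loc}(x')):H^1\longrightarrow H^2\oplus H^1(\bQ_p,U)
\]
represents $C^\str$. In particular $\Hom(H^1,\coker\Xi(0))=\cV(U)$.

The derivative of $\Xi$ with respect to $x'_i$ at $0$ has image $\pm\delta_i$ in this space. Indeed, this image sends $c$ to the obstruction to lifting $c$ to $U\otimes(1+\varepsilon\chi'_i)$, where $\varepsilon^2=0$, with constant localization at $p$. The constant lift of the cocycle $c$ has coboundary $\varepsilon\,\chi'_i\cup c$, and it remains a cocycle at every prime of $S$. So the obstruction is the class which defines $\delta_i$.

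Let $\mathbb A$ be the affine space of tuples of linear maps $H^1\to H^2\oplus H^1(\bQ_p,U)$, one for each $U$. Projecting the local terms to $H^1(K_\bp,M_y)$ turns such a tuple into one square matrix. Its determinant is a polynomial $D$ on $\mathbb A$, and $F_{Q'}^\pr(y,x')\doteq D(\Xi(x'))$.

We claim that $D\neq0$. By the Euler characteristic formula, $\dim H^1-\dim H^2$ is the dimension of the minus part of $U$ under complex conjugation. These dimensions add up to $2$. Choose each map $H^1\to H^2$ to be surjective. Since each $H^1(\bQ_p,U)$ surjects onto $H^1(K_\bp,M_y)$, we can send the sum of the kernels isomorphically onto $H^1(K_\bp,M_y)$. This proves the claim.

For each $U$, choose a complement $Z$ to the image of $\Xi(0)$, and identify $\bigoplus_U\Hom(H^1,Z)$ with $\cV_y$. The map
\[
\prod_U\GL(H^1)\times\cV_y\longrightarrow\mathbb A,\qquad(h,Y)\longmapsto(\Xi(0)+Y)h
\]
has surjective differential at $(1,0)$, so it is smooth there. It pulls $D$ back to $\det(h)D_0(Y)$, where $D_0(Y)=D(\Xi(0)+Y)$. Hence $D_0\neq0$. Let $\Phi_y$ be its lowest degree part.

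After a change of basis of the source which is the identity at $x'=0$, we can write $\Xi(x')=\Xi(0)+Y(x')$ with $Y(x')$ valued in $\cV_y$. The linear part of $Y(x')$ is $\pm\sum x'_i\delta_i$. Since the $\delta_i$ span, the coordinates of $Y(x')$ are part of a coordinate system of $E\llb x'\rrb$. This proves (1).

In case (G) there is only one $U$. The polynomial $D$ and its analogue $D^\dagger$ are then two different maximal minors of a generic matrix, so $DD^\dagger$ is square-free. By smoothness, $D_0D_0^\dagger$ is square-free at the origin. It remains so in the completion, and hence in $E\llb x'\rrb$.
\end{proof}

\subsection{The choice of the auxiliary data}\label{sec:choice}
We choose the data in two steps. The first depends only on the residual representation, and the second on a good point.

\begin{defn}
A power series in $T$ and $x$ is \emph{transverse} if its image in $\overline\bF\llb T,x_1\rrb$, with the other variables set to $0$, has the form $x_1^eG_1$, where $G_1(T,0)$ is neither zero nor a unit.

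An element of $\cO\llb T,x\rrb=\cO\llb\Gamma_\cyc\times\bZ_p^r\rrb$ is \emph{toric} if it has the form $h(\gamma)$, for a nonzero polynomial $h$ over $\cO$ and a nontrivial $\gamma\in\Gamma_\cyc\times\bZ_p^r$.
\end{defn}

We use the following remark twice. If a nonzero polynomial on a vector space factors through a linear map, then so does each of its divisors.

\begin{prop}\label{prop:first}
There is an auxiliary datum $Q$, with $r\geq2$, such that the reduction $\bar F_Q\in\bF\llb T,x\rrb$ of $F_Q$ is nonzero and every non-unit divisor of $\bar F_Q$ in $\overline\bF\llb T,x\rrb$ is transverse.
\end{prop}
\begin{proof}
Let $y$ be of type (R). Take $z\in G_\bQ$ acting trivially on $\bar W$ and on $\mu_p$, with nontrivial image in $\Gamma_\cyc$. It acts on $W_y$ by a scalar $\lambda\neq1$ in $1+T\bF\llb T\rrb$. So Proposition~\ref{prop:bock} applies, and $s=\lambda+\lambda^{-1}-2$ is a nonzero element of $T\bF\llb T\rrb$.

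The group $\cB$ spans $\cV_y$ and is a module over the infinite ring $\bF_p[s]$. Hence it is Zariski dense in $\cV_y$. Choose $\delta_2\in\cB$ with $\Phi_y(\delta_2)\neq0$, put $\delta_1=s\delta_2$, and complete these to a spanning family $\delta_1,\dots,\delta_r\in\cB$. Let $Q$ be an auxiliary datum with these Bockstein pairings. By Proposition~\ref{prop:lead}, the lowest degree part of $\bar F_Q$ in $x$ is a nonzero multiple of $\Phi_y(\sum x_i\delta_i)$.

Let $G$ be a non-unit divisor of $\bar F_Q$. Let $\Phi_G\in\overline\bF\llb T\rrb[x]$ be its lowest degree part in $x$, and $e$ the degree. It divides $\Phi_y(\sum x_i\delta_i)$ over $\overline\bF(\!(T)\!)$. By the remark above,
\[
\Phi_G(1,0,0,\dots)=\Phi_G(0,s,0,\dots)=s^e\,\Phi_G(0,1,0,\dots)\neq0 .
\]
If $e>0$, this element is divisible by $s$. If $e=0$, it equals $G(T,0)$. In both cases it is not a unit, so $G$ is transverse.
\end{proof}

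\begin{prop}\label{prop:second}
Let $Q$ be as in Proposition~\ref{prop:first}, and let $b$ be a good point. Then $Q$ can be enlarged to an auxiliary datum $Q'$ such that every irreducible factor $G$ of $F^\pr_{Q'}$ has the following properties:
\begin{enumerate}
\item $G$ is transverse;
\item $G^2\nmid F^\pr_{Q'}$ and $G\nmid F^{\dagger\pr}_{Q'}$;
\item $G$ divides no toric element.
\end{enumerate}
\end{prop}
\begin{proof}
Let $G_0$ be an irreducible factor of $F_Q^\pr\in R$. It is not associated to $\varpi$, because $\bar F_Q\neq0$. It cannot divide both a nonzero polynomial in $x_1$ and a nonzero polynomial in $x_2$. So some $x_i$ takes infinitely many values on its zeros in characteristic $0$. Choose two such zeros $y_1,y_2$, over a common field $E$, for which the numbers $\lambda_j=1+x_i(y_j)$ and their inverses are four distinct elements.

A suitable element of the inertia group at a prime of $\chi_i$ acts on $W_{y_j}$ by $\lambda_j$ and trivially on $\mu_{p^\infty}$. By Proposition~\ref{prop:bock}, there are finitely many new auxiliary characters whose pairings span $\cV_{y_1}\oplus\cV_{y_2}$. Let $Q'$ be obtained by adjoining these characters for all the factors $G_0$, and let $x'$ denote the new variables.

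Let $G$ be an irreducible factor of $F^\pr_{Q'}$. Its restriction to $x'=0$ is a non-unit divisor of $F_Q^\pr$. So (1) follows from Proposition~\ref{prop:first}. This restriction is divisible by some $G_0$. For the corresponding points, $G(y_1,x')$ and $G(y_2,x')$ are non-units of $E\llb x'\rrb$. Proposition~\ref{prop:lead}(2) shows that they are nonzero, and it gives (2).

Suppose that $G$ divides a toric element $h(\gamma)$. We may take $h$ irreducible. Write $\gamma=\gamma_0\prod(1+x'_i)^{a_i}$, with $\gamma_0\in R$ and $a_i\in\bZ_p$. Suppose first that all the $a_i$ vanish. Irreducible elements of $R$ stay prime in $R\llb x'\rrb$, so $G$ is associated to an element of $R$. Then $G(y_1,x')=0$, a contradiction.

Otherwise, $h(\gamma)(y_j,x')$ has no constant term. As $h$ is separable, its linear part is a nonzero multiple of $\ell=\sum a_ix'_i$. It is therefore irreducible in $E\llb x'\rrb$ and associated to $G(y_j,x')$. By Proposition~\ref{prop:lead}(1) and the remark above, $\ell$ factors through the map $x'\mapsto\sum x'_i\delta_i\in\cV_{y_j}$, for both $j=1$ and $j=2$. The product of these two maps is surjective, so their kernels together span the whole space. Hence $\ell=0$, a contradiction.
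\end{proof}

\section{The proof of Theorem~\ref{thm:upper}}\label{sec:upper}

\subsection{Two lemmas on torsion points}
For a character $\kappa$ of $\Gamma_\cyc$ and $\zeta\in\mu_{p^\infty}^r$, we write $(\kappa,\zeta)$ for the point of $R=\cO\llb T,x\rrb$ given by $\kappa$ and $x_i=\zeta_i-1$. We call such points \emph{test points}. They are the points at which the results of \S\ref{sec:BF} can be used.

\begin{lemma}\label{lem:test}
Let $G\in R$ be irreducible and transverse. If $h\in R$ vanishes at every test point at which $G$ vanishes, then $G$ divides $h$.
\end{lemma}
\begin{proof}
Put $t=x_1$, and let $e$ be the exponent in the definition of transversality. Consider the ring
\[
A=\cO\llb t,z_1,\dots,z_r\rrb/(\varpi-t^{e+1}z_1),
\]
and map $R$ to $A\llb T\rrb$ by $x_i\mapsto t^{e+1}z_i$ for $i\geq2$. The elements of $A$ are analytic functions on the domain
\[
\mathcal D=\big\{(t,x_2,\dots,x_r):\ |\varpi|,|x_2|,\dots,|x_r|<|t|^{e+1}<1\big\}.
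\]
In $A\llb T\rrb$, the element $G$ is divisible by $t^e$. Modulo the maximal ideal of $A$, the quotient is neither zero nor a unit. By Weierstrass preparation, $G\doteq t^eG_2$ for a distinguished polynomial $G_2\in A[T]$ of degree $m\geq1$.

Let $\theta\in A$ be a coefficient of the remainder of $h^m$ on division by $G_2$. At a point of $\mathcal D$ of the form $\zeta-1$, the series $h$ vanishes at all the roots of $G_2$. So $G_2$ divides $h^m$ there, and $\theta$ vanishes at this point.

Substituting $z_1=\varpi t^{-e-1}$ and $z_i=x_it^{-e-1}$ gives an expansion on $\mathcal D$,
\[
\theta=\sum_{j\in\bZ}\theta_j(x_2,\dots,x_r)\,t^j,\qquad\theta_j\in\cO\llb x_2,\dots,x_r\rrb .
\]
Fix $x_i=\zeta_i-1$ for $i\geq2$. We get a Laurent series in $t$, with coefficients in a discrete valuation ring, which converges on an annulus of outer radius $1$. If it is nonzero, then for $|t|$ close to $1$ the first term whose coefficient has minimal valuation dominates, and there are no zeros. But the series vanishes at $t=\zeta_1-1$ for all $\zeta_1$ of large order. So it is zero. Thus each $\theta_j$ vanishes at all torsion points, and $\theta=0$ on $\mathcal D$.

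Now take a point of $\mathcal D$ and a root of $G_2$ above it. By Taylor expansion, $G$ divides $h^m$ in the completed local ring of $R[1/p]$ at this point. By faithful flatness, it does so in the local ring itself. Since $G$ is prime and vanishes at the point, $G$ divides $h$ in $R$.
\end{proof}

\begin{lemma}\label{lem:special}
Let $G\in R$ be nonzero, and let $b$ be a good point. There is a product of toric elements which vanishes at every test point $(\kappa,\zeta)$ such that $\kappa$ is special and $G(\kappa,\zeta)=0$.
\end{lemma}
\begin{proof}
We use Monsky's theorem \cite[Theorem 2.6]{Mo}. It implies that the finite order characters of $\bZ_p^{r+1}$ which kill a nonzero element of its Iwasawa algebra lie in a finite union of sets $\{\chi:\chi(\gamma)=1\}$ with $\gamma\neq1$. The special characters form finitely many cosets of the group of finite order characters. Apply the theorem to the twists of $G$ by representatives of these cosets. The points in question then lie in finitely many sets on which a nontrivial $\gamma$ takes a constant value. Evaluate the minimal polynomials of these values at the corresponding $\gamma$, and take the product.
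\end{proof}

\subsection{The divisibility}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Fix $Q$ as in Proposition~\ref{prop:first}. Let $b$ be a good point, and choose $Q'$ as in Proposition~\ref{prop:second}. Write $F$, $F^\dagger$, $\sL$, $P$ for the specializations at $b$ of $F_{Q'}$, $F^\dagger_{Q'}$, $\sL_{Q'}$ and the Euler factor. Let $F_n,F_n^\dagger,\sL_n$ be their stage $n$ versions. We first show that $F$ divides $\sL$.

Let $\zeta$ be a tuple of $p$-power roots of unity, indexed by the characters in $Q'$. For almost all $n$, it defines a Dirichlet character which is trivial at the primes in $S$. Twisting $f$ accordingly gives a good point of higher tame level, with the same weights and the same Euler factors at $S$. By Lemma~\ref{lem:euler}, $P$ divides $\sL_n(T,\zeta)$. Hence it divides the limit $\sL(T,\zeta)$. The remainder of $\sL$ on Weierstrass division by $P$ thus vanishes for all $\zeta$, and so $P$ divides $\sL$.

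Next let $G$ be an irreducible factor of $F^\pr_{Q'}$. Let $h_1$ be the product of toric elements attached to $G$ by Lemma~\ref{lem:special}. Let $h_2$ be a nonzero coefficient of $F$, viewed as a power series in $T$. We claim that
\[
h=h_1h_2F^\dagger\sL
\]
vanishes at every test point $(\kappa,\zeta)$ with $G(\kappa,\zeta)=0$.

Because of the factors $h_1$ and $h_2$, we may assume that $\kappa$ is not special and that $F(T,\zeta)\neq0$. The series $F_n(T,\zeta)$ converge to $F(T,\zeta)$ uniformly on closed discs of radius less than $1$. By continuity of roots, they have zeros $\kappa_n$ converging to $\kappa$. For almost all $n$ the character $\kappa_n$ is not special, and Proposition~\ref{prop:BF} gives $(F_n^\dagger\sL_n)(\kappa_n,\zeta)=0$. Passing to the limit proves the claim.

By Lemma~\ref{lem:test}, $G$ divides $h$. By Proposition~\ref{prop:second}(3), it divides neither $h_1$ nor $P$, as both are products of toric elements. It does not divide $h_2$, since it would then be associated to a series not involving $T$, and so would not be transverse. It does not divide $F^\dagger=PF^{\dagger\pr}_{Q'}$, by Proposition~\ref{prop:second}(2). Hence $G$ divides $\sL$.

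The element $F^\pr_{Q'}$ is square-free and prime to $P$, so $F=PF^\pr_{Q'}$ divides $\sL$. Setting the new variables equal to $0$, we conclude that
\begin{equation}\label{eq:atb}
F_Q(b)\ \text{divides}\ \sL_Q(b)\qquad\text{for every good point }b .
\end{equation}

Finally we use that $Q$ does not depend on $b$. Since $\bar F_Q\neq0$, a change of the variables $T,x$ makes $F_Q\in B_0\llb T,x\rrb$ a unit times a distinguished polynomial in one of them. Weierstrass division by $F_Q$ commutes with specialization at points of $B_0$. By \eqref{eq:atb}, the coefficients of the remainder of $\sL_Q$ vanish at all good points. They are zero by Lemma~\ref{lem:dense}. So $F_Q$ divides $\sL_Q$ in $B\llb x\rrb$, and the theorem follows from \eqref{eq:origin}.
\end{proof}

\section{Proof of the Iwasawa--Greenberg main conjecture}\label{sec:mc}

\subsection{The input in weight two}\label{sec:input}
Let $\nu$ be a ring class character of $K$ whose conductor is divisible only by split primes, and put $\xi=\omega\nu$. Let $f$ be a newform of weight $2$, trivial character and square-free level $N_f$ prime to $p$, with residual representation $\bar\rho$. Let $\Gamma_K^+\subset\Gamma_K$ be the subgroup fixed by complex conjugation, and $\gamma^+$ a topological generator of it.

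Denote by $\cL_{f,K,\xi}$ the $p$-adic $L$-function of \cite{CLW}. It interpolates the same $L$-values as $\sL_{f,K,\xi}$, with powers of the CM periods in place of $H_\xi(g)/\Omega(g)$. The formula of Hida and Tilouine \cite{HT93} for the Petersson norm of a CM form gives
\begin{equation}\label{eq:compare}
\cL_{f,K,\xi}\doteq c_\xi\,\sL_{f,K,\xi},\qquad c_\xi=h_K\cL^{\mathrm{Katz}}_\xi/H_\xi ;
\end{equation}
see the proof of \cite[Theorem 8.2.1(2)]{CLW}. Here $h_K$ is the class number, and $\cL^{\mathrm{Katz}}_\xi\in\cO^\ur\llb\Gamma_\fp\rrb$ is the anticyclotomic Katz $p$-adic $L$-function with branch character $\nu^2$. We quote three results.

\begin{prop}\label{prop:cong}
The element $c_\xi$ lies in $\cO^\ur\llb\Gamma_\fp\rrb$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\nu=1$, and the discriminant $D_K$ is odd and different from $-3$;
\item[(b)] $\nu$ has order prime to $p$, $\nu^4\neq1$, and $\nu^2$ is nontrivial on the decomposition group at $\fp$.
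\end{enumerate}
\end{prop}

Case (a) is deduced from \cite{HT94,Ru} in \cite[\S2.4]{CGS}, where it is used to prove the integrality of the Greenberg type $p$-adic $L$-function. Case (b) is part of the anticyclotomic main conjecture proved in \cite{Hi06}.

\begin{thm}[{\cite[Theorem B]{Hs}}]\label{thm:mu}
Suppose that $\epsilon_v(\frac12,\mathrm{BC}(\pi_f)\times\nu)=1$ for every finite place $v$ not split in $K$. Then the restriction of $\cL_{f,K,\xi}$ to the central anticyclotomic line has $\mu$-invariant zero.
\end{thm}

Here $\mathrm{BC}(\pi_f)$ is the base change to $K$ of the automorphic representation of $f$. By the interpolation formulas, the restriction is a unit times the square of Hsieh's function (cf.\ \cite[\S2.4]{CGS}).

\begin{thm}[{\cite[Theorem 8.2.1(1)]{CLW}}]\label{thm:CLW}
Suppose that $N_f$ is divisible by a prime not split in $K$, and by $2$ if $2$ is not split in $K$. Then $a\cdot\ch_\Lambda(X_{f,K,\xi})\subset\cL_{f,K,\xi}\,\cO^\ur\llb\Gamma_K\rrb$ for some nonzero $a\in\cO\llb\Gamma_K^+\rrb$.
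\end{thm}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $p\geq5$ be split in $K$. Let $\bar\rho$ be a modular residual representation satisfying \eqref{eq:irr}, and $\xi$ an algebraic Hecke character of $K$.
\begin{enumerate}
\item For all $N$ and $S$, we have $\sL^S\in\Fitt_B(\mathbf X^S)$. In particular, $\sL_{\rho,K,\xi}\in\ch_\Lambda(X_{\rho,K,\xi})$ for every point $\rho$ of $\bT$.

\item Suppose that, for some $N$ and $S$, there is a local homomorphism from $B$ to a local domain under which $\sL^S$ and $\Fitt_B(\mathbf X^S)$ generate the same nonzero ideal. Then Conjecture~\ref{conj} holds for all $N$ and $S$.

\item Suppose that $\xi=\omega\nu$, with $\nu$ as in case \textup{(a)} or \textup{(b)} of Proposition~\ref{prop:cong}. Suppose also that $\bar\rho$ comes from a newform $f$ of weight $2$, trivial character and square-free level $N_f$ prime to $p$, such that:
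\begin{itemize}
\item[--] $2$ splits in $K$ or divides $N_f$;
\item[--] $\epsilon_v(\frac12,\mathrm{BC}(\pi_f)\times\nu)=1$ for every finite place $v$ not split in $K$ \textup{(}this holds if every prime dividing $N_f$ splits in $K$\textup{)}.
\end{itemize}
Then for all $N$ and $S$,
\[
\Fitt_B(\mathbf X^S)=(\sL^S)\qquad\text{in }B=\bT\llb\Gamma_K\rrb .
\]
Moreover $c_\xi$ is a unit, and for every point $\rho$ of $\bT$ the module $X_{\rho,K,\xi}$ is $\Lambda$-torsion, with
\[
\ch_\Lambda(X_{\rho,K,\xi})=(\sL_{\rho,K,\xi})\not\subset\varpi\Lambda .
\]
\end{enumerate}
\end{thm}

\begin{proof}
(1) This is Theorem~\ref{thm:upper} together with Lemma~\ref{lem:prim}.

(2) Let $(N',S')$ be any enlargement of the given pair. By (1) we can write $\sL^{S'}=u'F^{S'}$. By \eqref{eq:enlarge}, the image $u\in B$ of $u'$ satisfies $\sL^S\doteq uF^S$. By hypothesis, $u$ maps to a unit of the local domain. All the maps involved are local, so $u'$ is a unit. Thus the conjecture holds for $(N',S')$. By \eqref{eq:enlarge} again, it holds for every smaller pair, and hence for all pairs.

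(3) We first find a form $f'$ to which Theorem~\ref{thm:CLW} applies. If some non-split prime divides $N_f$, take $f'=f$. Otherwise $2$ splits in $K$. Choose a prime $q\nmid pN_fD_K$ whose Frobenius is a complex conjugation on $K$ and on the field cut out by $\bar\rho$. Then $q$ is inert in $K$, and $a_q(f)\equiv q+1\equiv0\bmod\varpi$. By Ribet's level raising theorem \cite{Ri}, $\bar\rho$ comes from a weight $2$ newform $f'$ with trivial character, whose level divides $N_fq$ and is divisible by $q$.

By \eqref{eq:enlarge}, we may enlarge $N$ and $S$ so that $f$ and $f'$ are both points of $\bT$. Write $\sL^S=uF^S$ and put $u_1=c_\xi u$. By Proposition~\ref{prop:cong}, $u_1$ lies in the local ring $B\hat\otimes_\cO\cO^\ur$. Let $\bar u_1\in\overline\bF\llb\Gamma_K\rrb$ be its reduction modulo the maximal ideal of $\bT$. By \eqref{eq:compare} and Lemma~\ref{lem:prim},
\[
(\cL_{f,K,\xi})=u_1(f)\ch_\Lambda(X_{f,K,\xi}),\qquad(\cL_{f',K,\xi})=u_1(f')\ch_\Lambda(X_{f',K,\xi})
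\]
as ideals of $\cO^\ur\llb\Gamma_K\rrb$.

Modulo $\varpi$, the central anticyclotomic line is defined by $\gamma^+=1$. So Theorem~\ref{thm:mu} and the first equality show that $\gamma^+-1$ does not divide $\bar u_1$. They also show that $\ch_\Lambda(X_{f,K,\xi})$ is nonzero modulo $\varpi$. By Lemma~\ref{lem:prim}, $F^S$ is then nonzero modulo the maximal ideal of $\bT$. Hence every $X_{\rho,K,\xi}$ is torsion, and its characteristic ideal is not contained in $\varpi\Lambda$.

In particular $\ch_\Lambda(X_{f',K,\xi})\neq0$. Theorem~\ref{thm:CLW} and the second equality now show that $u_1(f')$ divides a nonzero element $a$ of $\cO\llb\Gamma_K^+\rrb$. Since $\bar u_1\neq0$, we may assume that $\varpi\nmid a$. Then $\bar u_1$ divides a power of $\gamma^+-1$. As it is not divisible by $\gamma^+-1$, it is a unit. So $u_1$ is a unit, and therefore $u$ and $c_\xi$ are units. The equality at the points of $\bT$ follows from Lemma~\ref{lem:prim}.
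\end{proof}

\end{document}
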